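\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\DeclareMathOperator{\curv}{H}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}
\newcommand{\pv}{\mathrm{p.v.}\!}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\rho}{\varrho}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\theta}{\vartheta}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Extinction of the fractional mean curvature flow}
\author{Claude}
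\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer two questions on the disappearance of compact sets under the fractional mean curvature flow, for every dimension \(d\ge2\) and every order \(s\in(0,1)\). First, we bound the extinction time of an arbitrary compact set by the area of its boundary. This analogue of the Evans--Spruck estimate was known only for smooth convex flows. No bound in terms of volume is possible. Both facts follow from a space-time density estimate, obtained by adapting a maximal function argument of Kwa\'snicki and Thompson. Second, we show that the theorems of Gage--Hamilton and Huisken fail for this flow: sufficiently flat ellipsoids converge, after rescaling, to a slab.
\end{abstract}

\maketitle

\section{Introduction}

The mean curvature flow is the gradient flow of the perimeter and the basic model for an interface driven by surface tension. Under this flow every compact set disappears in finite time. Some of the founding results of the subject estimate this time and describe the shape of the set just before it.

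When the interactions across the interface have long range, the perimeter is replaced by the \emph{\(s\)-perimeter} of Caffarelli, Roquejoffre, and Savin \cite{CRS10}, and the mean curvature by the \emph{\(s\)-mean curvature}. For \(s\in(0,1)\) and \(E\subset\R^d\), \(d\ge2\), these are
\[
 \Per_s(E)=\int_E\int_{\R^d\setminus E}\frac{dy\,dx}{|x-y|^{d+s}},\qquad
 \curv_{s,E}(x)=\pv\int_{\R^d}\frac{\chi_{\R^d\setminus E}(y)-\chi_E(y)}{|x-y|^{d+s}}\,dy .
\]
A family of sets \(E_t\) moves by the \emph{fractional mean curvature flow} if its inward normal velocity is \(\curv_{s,E_t}\). The flow was introduced in \cite{CS10,Imb09}. The level set method, recalled in Section~\ref{sec:prelim}, defines \(E_t\) for every compact initial set \(E\) and all \(t\ge0\), and it extends the smooth flow past singularities. The \emph{extinction time} of \(E\) is
\[
 T(E)=\sup\{t\ge0 \text{ s.t. } E_t\neq\varnothing\}.
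\]

\subsection{Extinction}

\subsubsection{Classical mean curvature flow}
Comparison with balls bounds the classical extinction time by \(C(\diam E)^2\). Evans and Spruck \cite{ES92} proved the bound
\begin{equation}\label{eq:ES}
 T(E)\le C\,\mathcal H^{d-1}(\partial E)^{\frac2{d-1}},
\end{equation}
which is much better for long, thin sets. Their proof rests on the Michael--Simon inequality. As for the final shape, Gage and Hamilton \cite{GH86} for \(d=2\), and Huisken \cite{Hui84} for \(d\ge3\), proved that a smooth uniformly convex body shrinks to a point and converges to a ball after rescaling.

\subsubsection{Fractional mean curvature flow}
S\'aez and Valdinoci \cite{SV19} obtained the bound \(C(\diam E)^{1+s}\). Cabr\'e, Cozzi, and Csat\'o \cite{CCC23} proved the analogue of~\eqref{eq:ES} for \emph{convex} sets with \(C^2\) boundary, with \(T(E)\) replaced by the possibly shorter time for which the flow remains \(C^2\). Such extinction bounds have been one motivation for seeking a fractional Michael--Simon inequality on non-convex hypersurfaces, see \cite{Tho25}. Julin and Palatucci \cite{JP26} recently gave a counterexample to that inequality. Our first result shows that the extinction bound nevertheless holds for all sets.

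\begin{theorem}\label{thm:ES}
Let \(d\ge2\), \(s\in(0,1)\), and \(E\subset\R^d\) be compact. Then
\[
 T(E)\le C\,\mathcal H^{d-1}(\partial E)^{\frac{1+s}{d-1}} .
\]
The constant \(C\) depends only on \(d\) and \(s\).
\end{theorem}

Concerning the final shape, Chambolle, Novaga, and Ruffini \cite{CNR17} showed that the flow preserves convexity. Under the \emph{volume preserving} flow, smooth convex sets converge to balls \cite{CSV20,JL23}. Non-convex sets can develop neckpinches, even in the plane \cite{CSV18}. To our knowledge, it has remained open whether convex sets become round under the flow itself. The answer is negative.

\begin{theorem}\label{thm:ellipsoid}
Let \(d\ge2\) and \(s\in(0,1)\). There is an ellipsoid \(E\subset\R^d\) such that the ratio of the inradius of \(E_t\) to its diameter tends to zero as \(t\to T(E)^-\).
\end{theorem}

\subsection{Main results}
Throughout, we write
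\[
 p=1+s\in(1,2),
\]
and constants depend only on \(d\) and \(s\) unless we indicate otherwise. Let \(C_0>0\) be the \(s\)-mean curvature of the unit ball. A ball of radius \(r\) then evolves into the ball of radius \((r^p-pC_0t)^{1/p}\). We use the following notion of viscosity subsolution.

\begin{defn}[Subflows]
Let \(I\) be an interval. A family \((F_t)_{t\in I}\) of subsets of \(\R^d\) is a \emph{subflow} if its track \(\{(x,t)\text{ s.t. }x\in F_t\}\) is closed in \(\R^d\times I\) and:
\begin{enumerate}[label=(\roman*)]
\item for every \(x_0\in\R^d\), the function \(t\mapsto\dist(x_0,F_t)^p+pC_0t\) is non-decreasing;
\item whenever \(t\) is interior to \(I\), \(x\in F_t\), and \(\varphi\) is \(C^2\) in space, \(C^1\) in time, and non-negative on the track near \((x,t)\), with \(\varphi(x,t)=0\) and \(\nabla\varphi(x,t)\ne0\), we have
\[
 \partial_t\varphi(x,t)+|\nabla\varphi(x,t)|\curv_{s,F_t}(x)\le0 .
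\]
\end{enumerate}
\end{defn}

Kwa\'snicki and Thompson \cite{KT26} proved a universal volumetric density estimate for stationary subsolutions. They use the Hardy--Littlewood maximal inequality to find a point at which a small set is sparse at every scale, and then enlarge a ball about this point until it touches the set. At the contact point the nonlocal curvature is too large. We use their idea to prove the following.

\begin{theorem}\label{thm:density}
There is \(\delta>0\) such that if \(R>0\), \((F_t)\) is a subflow on \([-R^p,0]\), and \(0\in F_0\), then
\[
 \int_{-R^p}^0|F_t\cap B_R|\,dt\ge\delta R^{d+p}.
\]
\end{theorem}

For a flow, one contact controls only one time slice, which has measure zero. We therefore follow the distance from the sparse point to \(F_t\) over a whole time interval. Theorem~\ref{thm:density} takes the place of the Michael--Simon inequality, and it gives a stronger form of Theorem~\ref{thm:ES}.

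\begin{theorem}\label{thm:time}
Let \(E\subset\R^d\) be compact and \(U\supset E\) be bounded and open. Then
\[
 T(E)\le C\Per_s(U)^{\frac{1+s}{d-s}} .
\]
\end{theorem}

\begin{corollary}\label{cor:content}
If a compact set \(E\) is covered by open balls of radii \(r_i\), then \(T(E)\le C\bigl(\sum_i r_i^{d-s}\bigr)^{(1+s)/(d-s)}\). In particular, \(E\) vanishes instantly if \(\mathcal H^{d-s}(E)=0\).
\end{corollary}

The initial volume, on the other hand, gives no control. This is also a consequence of Theorem~\ref{thm:density}, now applied to the complement.

\begin{theorem}\label{thm:null}
There is a compact set \(E\subset\R^d\) with \(|E|=0\) and \(T(E)>0\).
\end{theorem}

For our last result, write points of \(\R^d\) as \((x,y)\in\R^{d-1}\times\R\), and let \(B'_r\) denote the closed ball of radius \(r\) about the origin in \(\R^{d-1}\). A \emph{symmetric body} is a compact convex set with non-empty interior that is invariant under \((x,y)\mapsto(-x,y)\) and \((x,y)\mapsto(x,-y)\).

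\begin{theorem}\label{thm:slab}
There is \(\epsilon_0>0\) with the following property. Let \(E\) be a symmetric body such that
\[
 B'_\ell\times\{0\}\subset E\subset\{|y|\le\epsilon_0\ell\}
\]
for some \(\ell>0\), and let \(a(t)=\max\{y\text{ s.t. }(0,y)\in E_t\}\). Then \(a(t)>0\) for \(t<T(E)\). As \(t\to T(E)^-\), we have \(a(t)\to0\), and \(a(t)^{-1}E_t\) converges to the slab \(\{|y|\le1\}\) locally in the Hausdorff distance.
\end{theorem}

Theorem~\ref{thm:ellipsoid} follows at once. The proof of Theorem~\ref{thm:slab} exploits the simplest case of the principle behind \cite{KT26}, that thin sets have large nonlocal curvature: a slab collapses in finite time. This fact was used earlier in \cite{CSV18} to produce neckpinches. Heuristically, the half-thickness \(h\) of a flat body behaves like \(h^{1+s}\approx c(T-t)-c'|x|^2\). The body then has thickness of order \((T-t)^{1/(1+s)}\) and length of order \((T-t)^{1/2}\), and the latter is much larger since \(s<1\). The rigorous argument is an improvement of flatness in the spirit of \cite{Sav07,CRS10}. For local flows, a degeneration of convex curves moving by small powers of their curvature was found by Andrews \cite{And02}.

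\subsection{Organisation of paper}
Section~\ref{sec:prelim} collects the facts on the level set flow that we need. Theorem~\ref{thm:density} is proved in Section~\ref{sec:density}. In Section~\ref{sec:time}, we deduce Theorems~\ref{thm:time}, \ref{thm:ES}, and~\ref{thm:null}, and Corollary~\ref{cor:content}. Section~\ref{sec:slab} contains the proof of Theorem~\ref{thm:slab}.

\section{Preliminaries on the level set flow}\label{sec:prelim}

Suppose that \(F\) is a Borel set, \(B=B_r(x_0)\) is disjoint from \(F\), and \(x\in\partial F\cap\partial B\). By \cite[Lemma 2.3]{KT26}, the curvature of \(F\) at \(x\) exists in \((-\infty,+\infty]\) and
\begin{equation}\label{eq:touch}
 \curv_{s,F}(x)=-C_0r^{-s}+2\int_{\R^d\setminus(F\cup B)}\frac{dy}{|x-y|^{d+s}} .
\end{equation}
In particular, condition (ii) above is meaningful. The next lemma is a special case of \cite[Lemma 3.3]{KT26}.

\begin{lemma}\label{lem:sparse}
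There is \(\beta>0\) such that, in the situation above, \(|F\cap B_{2r}(x_0)|\le\beta r^d\) implies \(\curv_{s,F}(x)\ge3r^{-s}\).
\end{lemma}

\begin{proof}
Let \(\lambda\in(0,1)\) and \(\beta=|B_\lambda|/4\). At least half of \(B_{\lambda r}(x)\) lies outside \(B\), so at least a quarter of it lies outside \(F\cup B\). Hence the integral in~\eqref{eq:touch} is at least \(\frac14|B_1|(\lambda r)^{-s}\), and it suffices to take \(\lambda\) small.
\end{proof}

Let \(E\) be compact. Choose a continuous function \(u_0\), equal to a negative constant outside a compact set, such that \(E=\{u_0\ge0\}\). The equation
\[
 \partial_tu(x,t)+|\nabla u(x,t)|\curv_{s,\{u(\cdot,t)\ge u(x,t)\}}(x)=0,\qquad u(\cdot,0)=u_0,
\]
has a unique continuous viscosity solution \cite{Imb09,CMP15}, and we set \(E_t=\{u(\cdot,t)\ge0\}\). We use the following known properties. For the first three, see \cite{Imb09,CMP15} and the appendix of \cite{CDNV19}.

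\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The compact set \(E_t\) does not depend on the choice of \(u_0\). The maps \(E\mapsto E_t\) preserve inclusions, form a semigroup, commute with isometries, and satisfy \((\lambda E)_{\lambda^pt}=\lambda E_t\).
\item\label{P2} If \((G_t)\) is a smooth family of smooth compact domains whose inward velocity exceeds \(\curv_{s,G_t}\) everywhere, and \(G_0\subset E\), then \(G_t\subset E_t\).
\item\label{P3} The families \(\{u(\cdot,t)\ge0\}\) and \(\{u(\cdot,t)\le0\}\) are subflows on \([0,+\infty)\).
\item\label{P4} (\cite{CMP15}) The solution \(u\) is the locally uniform limit, as \(\tau\to0^+\), of the minimising movements \(u_\tau\). Up to null sets, \(\{u_\tau(\cdot,t)>\lambda\}\) is obtained from a bounded superlevel set \(\{u_0>\lambda\}\) in \(\lfloor t/\tau\rfloor\) steps. Each step replaces a set \(G\) by a bounded minimiser of
\[
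 F\mapsto\Per_s(F)+\frac1\tau\int_F\bigl(\dist(x,G)-\dist(x,\R^d\setminus G)\bigr)\,dx .
\]
\item\label{P5} (\cite{CNR17}) If \(E\) is convex, then so is \(E_t\).
\end{enumerate}

In \ref{P3}, condition (i) is the comparison with shrinking balls, and (ii) says that the characteristic function is a viscosity subsolution. The latter is often stated with the curvature of a smooth test set containing \(F_t\). Letting the test sets shrink to \(F_t\) and applying Fatou's lemma in~\eqref{eq:touch} gives the form used here.

\begin{lemma}\label{lem:volume}
If \(E\) is compact and \(U\supset E\) is bounded and open, then \(|E_t|\le C\Per_s(U)^{d/(d-s)}\) for all \(t\ge0\).
\end{lemma}

\begin{proof}
Choose \(u_0\) equal to \(-2\) outside a compact set, with \(\{u_0\ge0\}=E\) and \(\{u_0>-1\}=U\). The integral in \ref{P4} is smallest for \(F=G\), so no step of the scheme increases \(\Per_s\). Hence \(V=\{u_\tau(\cdot,t)>-1\}\) satisfies \(\Per_s(V)\le\Per_s(U)\). For small \(\tau\), the set \(V\) contains \(E_t\). The result now follows from the fractional isoperimetric inequality \(|V|^{(d-s)/d}\le C\Per_s(V)\), see \cite[Lemma 6.1]{DPV12}.
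\end{proof}

\section{Proof of Theorem \texorpdfstring{\ref{thm:density}}{1.3}}\label{sec:density}

We first turn Lemma~\ref{lem:sparse} into a differential inequality: a subflow recedes from a point whenever it is sparse at the scale of its distance from that point.

\begin{lemma}\label{lem:distance}
Let \((F_t)\) be a subflow on \(J=[t',t'']\), and suppose that \(r(t)=\dist(x_0,F_t)\) is positive and finite on \([t',t'')\). Let \(J'\) be the set of \(t\in J\) for which \(|F_t\cap B_{2r(t)}(x_0)|>\beta r(t)^d\). Then
\[
 r(t'')^p\ge r(t')^p+3|J|-(3+pC_0)|J'| .
\]
\end{lemma}

\begin{proof}
Let \(m=r^p\). By (i), \(m\) is differentiable almost everywhere, \(m'\ge-pC_0\), and \(m(t'')-m(t')\ge\int_Jm'\). It remains to show that \(m'(t)\ge3\) at every interior point \(t\notin J'\) of differentiability.

Choose a \(C^1\) function \(\zeta\) touching \(m\) from below at \(t\), and a point \(x\in F_t\) nearest to \(x_0\). Applying (ii) to \(\varphi(y,\tau)=|y-x_0|^p-\zeta(\tau)\), and then Lemma~\ref{lem:sparse}, we obtain
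\[
 m'(t)=\zeta'(t)\ge p\,r(t)^s\curv_{s,F_t}(x)\ge3 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
By scaling, assume that \(R=1\). Let \(\mathcal F\) be the part of the track in \(B_1\times[-1,0]\), and suppose that \(|\mathcal F|<\delta\). Set
\[
 \Lambda=2(1+pC_0)^{1/p},\qquad \sigma=(1+2\Lambda)^{-1},\qquad Q_r(x,t)=B_r(x)\times(t-r^p,t+r^p).
\]
The cylinders \(Q_r\) are the balls of a metric for which Lebesgue measure is doubling. The associated maximal operator is therefore of weak type \((1,1)\), see \cite[Chapter I]{Ste93}. Thus, for \(\alpha\in(0,1)\), the maximal function of \(\chi_{\mathcal F}\) exceeds \(\alpha\) on a set of measure at most \(C\delta/\alpha\). If \(\delta/\alpha\) is small enough, there is a point \((x_0,t_0)\in B_\sigma\times(-2\sigma^p,-\sigma^p)\), not in \(\mathcal F\), such that
\begin{equation}\label{eq:sparsepoint}
 |\mathcal F\cap Q_r(x_0,t_0)|\le\alpha|Q_r|\qquad\text{for all }r>0 .
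\end{equation}

The function \(r(t)=\dist(x_0,F_t)\) is lower semicontinuous. It satisfies \(r(t_0)>0\) and \(r(0)^p\le|x_0|^p<-t_0\). Hence there is a first time \(t_1\in(t_0,0]\) at which \(r(t_1)^p\le t_1-t_0\). Let \(\tau=t_1-t_0\) and \(J=[t_1-\tau/2,t_1]\). By the choice of \(t_1\) and by (i),
\[
 \tau/2<r(t)^p\le(1+pC_0)\tau\qquad\text{for all }t\in J\setminus\{t_1\}.
\]
For these \(t\), we have \(B_{2r(t)}(x_0)\subset B_{\Lambda\tau^{1/p}}(x_0)\subset B_1\). With \(J'\) as in Lemma~\ref{lem:distance}, it follows from~\eqref{eq:sparsepoint} that
\[
 \beta(\tau/2)^{d/p}|J'|\le|\mathcal F\cap Q_{\Lambda\tau^{1/p}}(x_0,t_0)|\le C\alpha\tau^{1+d/p}.
\]
Thus \(|J'|\le C\alpha\tau\), and Lemma~\ref{lem:distance} gives
\[
 \tau\ge r(t_1)^p\ge\frac\tau2+\frac{3\tau}2-C\alpha\tau .
\]
Choosing first \(\alpha\) and then \(\delta\) small, we reach a contradiction.
\end{proof}

\section{Proof of Theorems \texorpdfstring{\ref{thm:time} and \ref{thm:null}}{1.4 and 1.6}}\label{sec:time}

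\begin{proof}[Proof of Theorem~\ref{thm:time}]
Suppose that \(t>0\) and \(x\in E_t\). Apply Theorem~\ref{thm:density} at \((x,t)\) with \(R=t^{1/p}\). Together with Lemma~\ref{lem:volume}, this gives
\[
 \delta t^{1+d/p}\le\int_0^t|E_\tau|\,d\tau\le Ct\Per_s(U)^{d/(d-s)},
\]
that is, \(t\le C\Per_s(U)^{p/(d-s)}\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:content}]
Let \(U\) be the union of a finite subcover. Since \(\Per_s\) is subadditive under unions, \(\Per_s(U)\le C\sum_ir_i^{d-s}\), and Theorem~\ref{thm:time} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ES}]
Let \(A>\mathcal H^{d-1}(\partial E)\). Cover \(\partial E\) by finitely many open balls whose radii satisfy \(\sum_ir_i^{d-1}\le CA\), and let \(U\) be the union of \(E\) and these balls. Then \(U\) is open and \(\partial U\) lies in the union of the corresponding spheres. Hence \(\Per(U)\le CA\), and \(|U|\le CA^{d/(d-1)}\) by the isoperimetric inequality. Consequently,
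\[
 \Per_s(U)=\int_{\R^d}\frac{|U\setminus(U+z)|}{|z|^{d+s}}\,dz\le\int_{\R^d}\frac{\min\{|U|,|z|\Per(U)\}}{|z|^{d+s}}\,dz\le CA^{\frac{d-s}{d-1}},
\]
and we conclude by Theorem~\ref{thm:time}.
\end{proof}

Theorem~\ref{thm:null} relies on the fact that small, well-separated holes are filled quickly. We write \(Z_r(\theta)=\bigcup_{z\in r\Z^d}B_{\theta r}(z)\).

\begin{lemma}\label{lem:holes}
There are \(\theta\in(0,\frac18)\) and \(\tau\in(0,1)\) such that if a compact set \(E\) contains \(B_{2r}(x)\setminus Z_r(2\theta)\), then \(x\in E_{\tau r^p}\).
\end{lemma}

\begin{proof}
Assume that \(r=1\). Choose \(u_0\) with \(\{u_0>0\}=\inte E\), and let \(F_t=\{u(\cdot,t)\le0\}\). Fix \(M\) with \(|B_3|<\delta M^d\). Let \(\tau=(M\theta)^p\), where \(\theta\in(0,\frac18)\) is so small that
\[
 (M+3)\theta<\tfrac12\qquad\text{and}\qquad 8^{-p}-pC_0\tau>(\tfrac18-\theta)^p .
\]
This is possible because \(p>1\).

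Let \(y\in B_1(x)\setminus Z_1(3\theta)\). Moving away from the nearest lattice point if necessary, we find \(y'\) with \(|y-y'|\le\frac18-\theta\) and \(\dist(y',\Z^d)\ge\frac18+2\theta\). Then \(B_{1/8}(y')\) is disjoint from \(F_0\), so (i) shows that \(y\notin F_t\) for \(t\le\tau\).

Thus \(F_t\cap B_1(x)\subset Z_1(3\theta)\) for \(t\le\tau\). At most one ball of \(Z_1(3\theta)\) meets \(B_{M\theta}(x)\), so \(|F_t\cap B_{M\theta}(x)|\le|B_{3\theta}|<\delta(M\theta)^d\). Theorem~\ref{thm:density} now gives \(x\notin F_\tau\), and hence \(x\in E_\tau\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:null}]
Let \(t_0\) be half the extinction time of \(\overline B_{1/2}\). Choose \(N\) with \(2/(N-1)\le\min\{\theta,t_0\}\), and set
\[
 r_k=N^{-k},\qquad E^m=\overline B_1\setminus\bigcup_{k=1}^mZ_{r_k}(\theta),\qquad E=\bigcap_{m\ge0}E^m .
\]
Every ball of radius \(\sqrt d\,r_k\) contains a ball of \(Z_{r_k}(\theta)\). Hence \(E\) has no density points, and \(|E|=0\).

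Let \(\eta_k=2\sum_{i>k}r_i\le\theta r_k\) and \(A_k=\{x\text{ s.t. }\dist(x,\R^d\setminus E^k)\ge\eta_k\}\). If \(x\in A_{k-1}\), then \(B_{2r_k}(x)\setminus Z_{r_k}(2\theta)\subset A_k\). By Lemma~\ref{lem:holes}, the flow of \(A_k\) contains \(A_{k-1}\) at time \(\tau r_k^p\). Since \(E^m\supset A_m\), the flow of \(E^m\) contains \(A_0\supset\overline B_{1/2}\) at time \(\tau\sum_{k=1}^mr_k^p\le t_0\). It therefore contains the origin at time \(t_0\), for every \(m\).

Finally, let \(u\) define the flow of \(E\). For every small \(\eta>0\), the set \(\{u_0+\eta\ge0\}\) contains some \(E^m\), so \(u(0,t_0)+\eta\ge0\) by \ref{P1}. Hence \(0\in E_{t_0}\).
\end{proof}

\section{Proof of Theorem \texorpdfstring{\ref{thm:slab}}{1.7}}\label{sec:slab}

In this section, \(n=d-1\) and \(\psi(x)=1+|x|^2\). The slab \(\{|y|\le a\}\) has curvature \(c_0a^{-s}\) for some \(c_0>0\). Hence the flow of the unit slab has half-thickness
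\[
 g(t)=(1-t/t_*)^{1/p},\qquad\text{where }t_*=(pc_0)^{-1}.
\]
If \(E\) is a symmetric body, then \(E_t\) is convex and has the same symmetries, by \ref{P1} and \ref{P5}. We define its \emph{profile} by
\[
 h(x,t)=\max\{y\text{ s.t. }(x,y)\in E_t\},
\]
with \(h(x,t)=0\) if there is no such \(y\). The function \(h(\cdot,t)\) is even, concave where it is positive, and largest at \(0\). We always choose \(u_0\) with \(\{u_0>0\}=\inte E\). We begin with the absence of fattening, which is known \cite{CNR17,CDNV19}, and include the short proof.

\begin{lemma}\label{lem:nofat}
If \(E\) is a symmetric body, then \(\inte E_t=\{u(\cdot,t)>0\}\). Consequently, \((\R^d\setminus\inte E_t)\) is a subflow, and \(h\) is continuous at every \((x,t)\) with \((x,0)\notin\partial E_t\).
\end{lemma}

\begin{proof}
For \(\lambda>1\), we have \(\lambda^{-1}E\subset\{u_0\ge\eta\}\) for some \(\eta>0\). By \ref{P1}, \(u(\cdot,t)>0\) on \(\lambda^{-1}E_{\lambda^pt}\). If \(X\in\inte E_t\), then comparison with a ball gives \(\lambda X\in E_{\lambda^pt}\) for \(\lambda\) close to \(1\), so \(u(X,t)>0\). The reverse inclusion is clear. The remaining assertions follow from \ref{P3} and the continuity of \(u\).
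\end{proof}

The next lemma shows that a very flat set does not collapse much faster than a slab.

\begin{lemma}\label{lem:ellipsoid}
For every \(\kappa\in(0,1)\), there is \(\ell_0=\ell_0(d,s,\kappa)\) with the following property. If \(a_0\in(0,1]\) and a compact set \(E\) contains \(\{|x|^2/\ell_0^2+y^2/a_0^2\le1\}\), then \((0,a(t))\in E_t\) as long as
\[
 a(t)^p:=a_0^p-(1+\kappa)t/t_*\ge\kappa .
\]
\end{lemma}

\begin{proof}
Let \(\ell(t)=\ell_0(a(t)/a_0)^\mu\), with \(\mu\ge1\) to be chosen, and let \(G_t=\{|x|^2/\ell^2+y^2/a^2\le1\}\). For given \(\mu\) and \(\kappa\), the ratio \(\eta=a/\ell\) is uniformly small if \(\ell_0\) is large. At a point of \(\partial G_t\), put \(\xi=|x|/\ell\) and \(N=(1-\xi^2+\eta^2\xi^2)^{1/2}\le1\). The outward normal is \(\nu=N^{-1}(\eta x/\ell,y/a)\), and the inward velocity is
\[
 (1+\kappa)c_0a^{-s}N^{-1}\bigl(1+(\mu-1)\xi^2\bigr).
\]
The chord of \(G_t\) through this point parallel to \(\omega=(\omega',\omega_d)\in\partial B_1\) has length \(2aN|\omega\cdot\nu|/(\eta^2|\omega'|^2+\omega_d^2)\). In polar coordinates, we therefore obtain
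\[
 \curv_{s,G_t}=(aN)^{-s}J(\nu,\eta),\qquad J(\nu,\eta)=\frac1s\int_{\partial B_1}\biggl(\frac{\eta^2|\omega'|^2+\omega_d^2}{2|\omega\cdot\nu|}\biggr)^{s}d\omega .
\]
Since \(s<1\), the function \(J\) is continuous on \(\partial B_1\times[0,1]\). The same computation for the slab shows that \(J(\pm e_d,0)=c_0\).

Take \(\mu=2\max J/c_0\). Then the velocity exceeds the curvature where \(\xi^2\ge\frac12\). Where \(\xi^2\le\frac12\), the normal \(\nu\) is within \(C\eta\) of \(\pm e_d\), so \(J<(1+\kappa)c_0\) for large \(\ell_0\), and the same conclusion holds. The result follows from \ref{P2}.
\end{proof}

We now expand the curvature about a slab. For \(z\in\R^n\), let
\[
 K(z,\tau)=(|z|^2+\tau^2)^{-\frac{n+p}2},\qquad
 \Phi(z;a,b)=2\int_b^a\bigl(K(z,a-y)+K(z,a+y)\bigr)\,dy .
\]
Suppose that \(h\ge0\) is a bounded Borel function on \(\R^n\) which is \(C^2\) near \(x\), and that \(a=h(x)>0\). Subtracting the slab of half-thickness \(a\), we find that the curvature of \(\{|y|\le h\}\) at \((x,a)\) equals
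\begin{equation}\label{eq:graph}
 c_0a^{-s}+\pv\int_{\R^n}\Phi(z;a,h(x+z))\,dz .
\end{equation}
The function \(\Phi\) is decreasing in \(b\), and \(-\partial_b\Phi(z;a,a)=k_a(z):=2K(z,0)+2K(z,2a)\).

We will compare \(h\) with functions of quadratic growth, which are not integrable against \(k_a\). For this reason we treat short and long interactions separately. Fix a smooth radial function \(\theta:\R^n\to[0,1]\) that equals \(1\) in \(B_1'\) and vanishes outside \(B_2'\). For \(R\ge2\), set \(\theta_R(z)=\theta(z/R)\) and
\begin{align*}
 \mathcal L_tv(x)&=\pv\int_{\R^n}\bigl(v(x+z)-v(x)\bigr)\theta_R(z)k_{g(t)}(z)\,dz,\\
 j(z)&=4(1-\theta_R(z))|z|^{-n-p}.
\end{align*}
Any additional dependence of a constant is shown by subscripts. The first of the next two lemmas says that the short interactions are smoothing, uniformly up to time \(t_*\).

\begin{lemma}\label{lem:linear}
Let \(v_0\) be smooth and even, with all derivatives of polynomial growth. Suppose that \(|\nabla v_0|\le1+|x|\) and \(|D^2v_0|\le M(1+|x|)\). Then \(\partial_tv=\mathcal L_tv\) has a solution on \(\R^n\times[0,t_*)\) with \(v(\cdot,0)=v_0\) which is even and smooth in \(x\), is \(C^1\) in \(t\), and satisfies
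\[
 |\nabla v|\le C(1+|x|),\qquad|D^2v|\le CM(1+|x|),\qquad|v(0,t)-v_0(0)|\le C_R .
\]
Moreover, \(|v(x,t)-v(0,t)|\le C|x|^2\) for \(t\ge t_*/2\).
\end{lemma}

\begin{proof}
Let \(\pi_t(z)=\theta_R(z)\int_0^tk_{g(\tau)}(z)\,d\tau\). Let \(P_t\) be the symmetric infinitely divisible probability measure with Fourier transform \(\exp\bigl(-\int(1-\cos(\xi\cdot z))\pi_t(z)\,dz\bigr)\). Since \(\pi_t\) has bounded support, \(P_t\) has moments of all orders, and \(v(\cdot,t)=P_t*v_0\) solves the equation.

We have \(\pi_t\le4t_*|z|^{-n-p}\) and \(1<p<2\). Separating small and large jumps, we obtain
\[
 \int|z|\,dP_t\le\biggl(\int_{|z|\le1}|z|^2\pi_t\,dz\biggr)^{1/2}+\int_{|z|>1}|z|\pi_t\,dz\le C,\qquad\int|z|^2\,dP_t\le C_R .
\]
These bounds give the first three estimates.

If \(t\ge t_*/2\), then \(\pi_t\ge t_*|z|^{-n-p}\chi_{B_1'}\). Hence \(P_t=S*P'\), where \(S\) corresponds to this last density and \(P'\) to the remainder. The Fourier transform of \(S\) is a Schwartz function depending only on \(d\) and \(s\), so the same is true of \(S\). The first moment of \(P'\) is at most \(C\), as above. Thus \(D^2v=\nabla S*P'*\nabla v_0\) is bounded by \(C\) in \(B_1'\). Since \(v\) is even, the last assertion follows for \(|x|\le1\). For \(|x|\ge1\), it follows from the gradient bound.
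\end{proof}

The second says that the contribution of the long interactions is nearly independent of the point.

\begin{lemma}\label{lem:tail}
Let \(h:\R^n\to[0,1]\) be Borel and even. Suppose that \(D=h(0)-h\) satisfies \(0\le D\le A\psi\), and let \(f=\int Dj\,dz\). Then \(0\le f\le CA^{p/2}\) and
\[
 \biggl|\int(1-\theta_R(z))\Phi(z;h(x),h(x+z))\,dz-f\biggr|\le CAR^{-p}\psi(x)\qquad\text{for all }x\in\R^n.
\]
\end{lemma}

\begin{proof}
First, \(f\le C\int\min\{1,A|z|^2\}|z|^{-n-p}\,dz=CA^{p/2}\). Next, for \(a,b\in[0,1]\),
\[
 \bigl|\Phi(z;a,b)-4(a-b)|z|^{-n-p}\bigr|\le C|a-b||z|^{-n-p-2}.
\]
Also, \(\int j\le CR^{-p}\). Hence, up to an error of at most \(CAR^{-p}\psi(x)\), the expression to be estimated equals
\[
 \int\bigl(D(x+z)-D(z)\bigr)j(z)\,dz=\frac12\int D(z)\bigl(j(z+x)+j(z-x)-2j(z)\bigr)\,dz ,
\]
where we used that \(D\) is even. The region \(|z|\le2|x|\) contributes at most \(CA\psi(x)\int j\). For \(|z|>2|x|\), the second difference of \(j\) vanishes unless \(|z|>R/2\), and it is bounded by \(C|x|^2|z|^{-n-p-2}\). This region therefore contributes at most \(CA|x|^2R^{-p}\).
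\end{proof}

We say that a symmetric body with profile \(h\) and \(a=h(0)\) is \emph{\(\epsilon\)-flat} if
\[
 1-h(x)/a\le\epsilon\psi(x/a)\qquad\text{for all }x\in\R^n .
\]
This notion is invariant under scaling. The main step of the proof is that flatness improves along the flow.

\begin{lemma}\label{lem:improve}
There are \(\rho\in(0,\frac12)\) and \(\epsilon_0>0\) with the following property. Let \(E\) be an \(\epsilon\)-flat symmetric body with \(0<\epsilon\le\epsilon_0\) and \(h(0,0)=1\), and let \(t_1=(1-\rho^p)t_*\). Then \(h(0,t)\in[g(t)/2,g(t)]\) for \(t\le t_1\), and \(E_{t_1}\) is an \(\frac\epsilon2\)-flat symmetric body.
\end{lemma}

\begin{proof}
We will choose first \(\rho\), then \(R\), and then \(\epsilon_0\). We write \(o(1)\) for quantities that tend to zero as \(\epsilon\to0\) for fixed \(\rho\) and \(R\), uniformly in everything else. Note that \(\rho\le g\le1\) on \([0,t_1]\). Set
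\[
 w=h^p,\qquad\kappa=\frac{\rho^p}{34C_2},\qquad L=\Bigl(\frac\kappa\epsilon\Bigr)^{1/2},
\]
where \(C_2\ge23\) is specified in Step 2 and depends only on \(d\) and \(s\). We may assume that \(L\ge\max\{2R,\ell_0\}\), with \(\ell_0\) as in Lemma~\ref{lem:ellipsoid}.

\smallskip
\emph{Step 1: a rough bound.} We claim that
\begin{equation}\label{eq:rough}
 g^p-21\kappa\le w\le g^p\qquad\text{in }B'_{2L}\times[0,t_1].
\end{equation}
By flatness, \(h(\cdot,0)\ge1-10\kappa\) in \(B'_{3L}\). The lower bound follows from Lemma~\ref{lem:ellipsoid} with \(a_0=1-10\kappa\), applied about each point of \(B'_{2L}\times\{0\}\). Next, \(E_t\) lies in the slab of half-thickness \(h(0,t)\), so its curvature at \((0,h(0,t))\) is at least \(c_0h(0,t)^{-s}\). By (ii), the continuous function \(w(0,\cdot)\) has derivative at most \(-pc_0\) in the viscosity sense. This gives the upper bound. Since \(21\kappa\le\rho^p/2\), the assertion on \(h(0,t)\) follows, and \(E_t\) has non-empty interior for \(t\le t_1\).

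\smallskip
\emph{Step 2: an approximate solution.} The function \(1-h(\cdot,0)\) is convex in \(B'_{3L}\) and lies between \(0\) and \(\epsilon\psi\). Hence \(\tilde v=(1-w(\cdot,0))/\epsilon\) satisfies \(|\nabla\tilde v|\le C(1+|x|)\) almost everywhere in \(B'_L\). Compose \(\tilde v\) with the nearest point projection onto \(B'_L\), and mollify at scale \(R^{-2}\). We obtain an even function \(v_0\) with
\[
 |\nabla v_0|+R^{-2}|D^2v_0|\le C(1+|x|)\ \text{ in }\R^n,\qquad|v_0-\tilde v|\le CR^{-2}\psi\ \text{ in }B'_L .
\]
Let \(v\) be the solution with initial datum \(v_0\) given by Lemma~\ref{lem:linear} and linearity. Then \(|v(x,t)-v(0,t)|\le C_1\psi(x)\), where \(C_1\) depends only on \(d\) and \(s\). We take \(C_2=23+5C_1\).

Let \(D(z,t)=h(0,t)-h(z,t)\) and \(f(t)=\int D(z,t)j(z)\,dz\). By Lemma~\ref{lem:nofat} and dominated convergence, \(f\) is continuous on \([0,t_1]\). Define
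\[
 W(x,t)=g(t)^p-p\int_0^tg(\tau)^sf(\tau)\,d\tau-\epsilon v(x,t).
\]
To measure the difference between \(w\) and \(W\), set
\[
 q(x)=C_2\kappa\frac{|x|^4}{L^4},\qquad\Psi(x)=1+R^{s-1}|x|^2,\qquad
 e(t)=\max_{x\in B'_L}\frac{|w(x,t)-W(x,t)|-q(x)}{\epsilon\Psi(x)} .
\]
We have
\begin{equation}\label{eq:weights}
 \Psi\le\psi\le R^{1-s}\Psi,\qquad0\le\mathcal L_t\Psi\le C,\qquad q\le C_2\epsilon|x|^2\ \text{ in }B'_L .
\end{equation}
The function \(e\) is continuous and non-negative, and \(e(0)\le CR^{-p}<1\) for large \(R\). Let \(t_2\in(0,t_1]\) be maximal with the property that \(e\le1\) on \([0,t_2]\).

Let \(t\le t_2\). In \(B'_L\), we have \(w(0,t)-w(x,t)\le C\epsilon\psi(x)\). Outside \(B'_L\), we have \(D\le1\le\epsilon\psi/\kappa\). Therefore, using Lemma~\ref{lem:tail} for the second bound,
\begin{equation}\label{eq:boot}
 D\le C_\rho\epsilon\psi,\qquad f\le C_\rho\epsilon^{p/2},\qquad|W-g^p|\le C_1\epsilon\psi+C_{\rho,R}\epsilon^{p/2}
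\end{equation}
in \(\R^n\times[0,t_2]\). Since \(\epsilon\psi\le5\kappa\) in \(B'_{2L}\), we obtain \(|W-g^p|\le(5C_1+1)\kappa\) there if \(\epsilon\) is small. Together with~\eqref{eq:rough}, this gives
\begin{equation}\label{eq:lateral}
 |w-W|<C_2\kappa\le q\qquad\text{for }L\le|x|\le2L,\ t\le t_2 .
\end{equation}

\smallskip
\emph{Step 3: a differential inequality for \(e\).} We claim that if a \(C^1\) function \(\zeta\) touches \(e\) from above at \(t\in(0,t_2)\), then
\begin{equation}\label{eq:ode}
 \zeta'(t)\le C\zeta(t)+C_\rho R^{-2s}+o(1).
\end{equation}
Let \(x\) be a point where the maximum defining \(e(t)\) is attained. By~\eqref{eq:lateral}, \(|x|<L\). Choose the sign in
\[
 V=W\pm(q+\epsilon\zeta\Psi)
\]
so that \(V(x,t)=w(x,t)\). Then \(\pm(V-w)\ge0\) near \((x,t)\), and also in \(B'_{2L}\times\{t\}\) by~\eqref{eq:lateral}. On the latter set, \(|V-g^p|\le17C_2\kappa=\rho^p/2\). We may thus define \(b=V^{1/p}\).

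Let \(a=b(x,t)=h(x,t)\) and \(\gamma=\epsilon(1+|x|)\le2\sqrt\epsilon\). From now on we omit the time variable. By Lemma~\ref{lem:linear} and~\eqref{eq:boot},
\begin{gather*}
 |\nabla V|+|\nabla b|+|D^2b|\le C_{\rho,R}\gamma\quad\text{in }x+B'_{2R},\\
 |a-g|\le C_{\rho,R}\bigl(\epsilon^{p/2}+\epsilon\psi(x)\bigr).
\end{gather*}
Also, \(|\mathcal L_tq(x)|\le C_{\rho,R}\epsilon^2\psi(x)\). Since \(p>1\), it follows that
\begin{equation}\label{eq:small}
 \gamma^2+|a-g|(\gamma+f)+|\mathcal L_tq(x)|=o(1)\,\epsilon\psi(x).
\end{equation}

Set
\[
 \mathcal N=\pv\int\theta_R(z)\Phi(z;a,b(x+z))\,dz,\qquad
 \mathcal T=\int(1-\theta_R(z))\Phi(z;a,h(x+z))\,dz .
\]
Compare \(E_t\) with the set whose profile is \(b\) near \(x\) and \(h\) elsewhere. By~\eqref{eq:graph} and the monotonicity of \(\Phi\), we have \(\pm\curv_{s,E_t}(x,a)\ge\pm(c_0a^{-s}+\mathcal N+\mathcal T)\). We apply (ii) with \(\varphi=\pm(b-y)\), to \(E_t\) for the upper sign and to \(\R^d\setminus\inte E_t\) for the lower one. This yields
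\[
 \pm\Bigl(\partial_tb+\sqrt{1+|\nabla b|^2}\,\bigl(c_0a^{-s}+\mathcal N+\mathcal T\bigr)\Bigr)\le0 .
\]
The sum in the inner brackets is bounded by \(C_{\rho,R}\) in absolute value. Multiplying by \(pa^s\), we obtain
\begin{equation}\label{eq:visc}
 \pm\bigl(\partial_tV+pc_0+pa^s\mathcal N+pa^s\mathcal T\bigr)\le C_{\rho,R}\gamma^2 .
\end{equation}

We next linearise \(\mathcal N\). For \(|z|\le2R\), write \(\Delta(z)=b(x+z)-a\). Then
\[
 \Phi(z;a,b(x+z))=-k_a(z)\Delta(z)-2\int_0^{\Delta(z)}\bigl(K(z,\tau)-K(z,0)\bigr)\,d\tau+O_\rho\bigl(\Delta(z)^2\bigr).
\]
The integrand is even in \(\tau\) and in \(z\), and it is bounded in absolute value by \(C\tau^2|z|^{-n-p-2}\). Moreover,
\[
 |\Delta(z)|\le C_{\rho,R}\gamma|z|,\qquad|\Delta(z)+\Delta(-z)|\le C_{\rho,R}\gamma|z|^2 .
\]
Hence the sum of the integral terms for \(z\) and \(-z\) is bounded by \(C_{\rho,R}\gamma^3|z|^{2-n-p}\), which is integrable in \(B'_{2R}\). We also have \(pa^s\Delta(z)=V(x+z)-V(x)+O_\rho(\Delta(z)^2)\) and \(|k_a-k_g|\le C_\rho|a-g|\). Altogether,
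\begin{equation}\label{eq:near}
 |pa^s\mathcal N+\mathcal L_tV(x)|\le C_{\rho,R}\bigl(\gamma^2+|a-g|\gamma\bigr).
\end{equation}
For \(\mathcal T\), Lemma~\ref{lem:tail} and~\eqref{eq:boot} give
\begin{equation}\label{eq:far}
 |pa^s\mathcal T-pg^sf|\le C_\rho R^{-p}\epsilon\psi(x)+C_\rho|a-g|f .
\end{equation}
Finally, by the definition of \(W\) and the equation for \(v\),
\[
 \partial_tV+pc_0-\mathcal L_tV+pg^sf=\pm\bigl(\epsilon\zeta'\Psi-\epsilon\zeta\mathcal L_t\Psi-\mathcal L_tq\bigr).
\]
Combining this identity with~\eqref{eq:small}--\eqref{eq:far} and dividing by \(\epsilon\), we arrive at
\[
 \zeta'\Psi(x)\le\zeta\mathcal L_t\Psi(x)+\bigl(C_\rho R^{-p}+o(1)\bigr)\psi(x).
\]
By~\eqref{eq:weights} and \(1-s-p=-2s\), this proves~\eqref{eq:ode}.

\smallskip
\emph{Step 4: conclusion.} By Step 3, \(e\) is a viscosity subsolution of a linear ordinary differential equation. Since \(t_2\le t_*\) and \(e(0)\le CR^{-2s}\), comparison gives \(e\le C_\rho R^{-2s}+o(1)\) on \([0,t_2]\). Given \(\rho\), choose \(R\) and then \(\epsilon_0\) so that this bound is at most \(\rho^2<1\). Then \(t_2=t_1\).

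Since \(t_1\ge t_*/2\), the last assertion of Lemma~\ref{lem:linear} and~\eqref{eq:weights} give
\[
 w(0,t_1)-w(x,t_1)\le C\epsilon|x|^2+q(x)+2\rho^2\epsilon\psi(x)\le C_3\epsilon(\rho^2+|x|^2)\qquad\text{in }B'_L ,
\]
where \(C_3\) does not depend on \(\rho\) or \(R\). Let \(a_1=h(0,t_1)\in[\rho/2,\rho]\). For \(x\in B'_L\),
\[
 1-\frac{h(x,t_1)}{a_1}\le1-\frac{w(x,t_1)}{a_1^p}\le4C_3a_1^{2-p}\epsilon\,\psi(x/a_1)\le4C_3\rho^{1-s}\epsilon\,\psi(x/a_1).
\]
For \(x\notin B'_L\), the left-hand side is at most \(1\), while
\[
 \frac\epsilon2\psi(x/a_1)\ge\frac\kappa{2\rho^2}=\frac{\rho^{s-1}}{68C_2}.
\]
Thus \(E_{t_1}\) is \(\frac\epsilon2\)-flat, provided that \(\rho^{1-s}\max\{8C_3,68C_2\}\le1\). Since \(s<1\), we can fix such a \(\rho\in(0,\frac12)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slab}]
By convexity, \(1-h(x,0)/a(0)\le|x|/\ell\le\epsilon_0|x|/a(0)\), so \(E\) is \(\epsilon_0\)-flat. We apply Lemma~\ref{lem:improve} repeatedly, rescaling and restarting the flow by \ref{P1}. This gives times \(0=\tau_0<\tau_1<\dots\) such that, with \(a_k=a(\tau_k)\), the body \(E_{\tau_k}\) is \(2^{-k}\epsilon_0\)-flat and
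\[
 \tau_{k+1}=\tau_k+t_1a_k^p,\qquad a_{k+1}\le\rho a_k,\qquad\tfrac12\rho a_k\le a(t)\le a_k\ \text{ for }t\in[\tau_k,\tau_{k+1}].
\]
Hence \(\tau_k\) increases to a finite limit \(\tau_\infty\), and \(a(t)\) is positive for \(t<\tau_\infty\) and tends to zero as \(t\to\tau_\infty^-\). By Lemma~\ref{lem:nofat}, the convex set \(E_{\tau_\infty}\) has empty interior. It therefore lies in a hyperplane, and vanishes instantly by Corollary~\ref{cor:content}. Thus \(\tau_\infty=T(E)\).

Finally, fix any \(\kappa\in(0,\rho^p/42)\). For large \(k\), the proof of~\eqref{eq:rough} applies to \(a_k^{-1}E_{\tau_k}\) with this \(\kappa\) and with \(L=(2^k\kappa/\epsilon_0)^{1/2}\), which tends to infinity. Since \(\kappa\) is arbitrary,
\[
 a_k^{-1}h(a_kx,\tau_k+a_k^pt)\to g(t)\qquad\text{as }k\to\infty,
\]
locally uniformly in \(x\) and uniformly in \(t\in[0,t_1]\). It follows that \(h(a(t)x,t)/a(t)\to1\) locally uniformly in \(x\) as \(t\to T(E)^-\), which is the asserted convergence.
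\end{proof}

\end{document}
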